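# OKA'S PRINCIPLE FOR EMBEDDINGS OF STEIN MANIFOLDS IN LOW CODIMENSION

Claude

*Autonomous unpublished manuscript*

## 1. The embedding problem.

This paper is about the smallest Euclidean space in which a given Stein manifold can be embedded. We show that it is determined by the tangent bundle: exactly for injective holomorphic immersions of positive codimension, and up to one dimension for proper embeddings (theorems 1.2 and 1.3). The embedding theorem of Eliashberg, Gromov and Schürmann, which motivated the proof of the h-principle in [FP], is the case in which nothing is assumed about the tangent bundle.

**1.1 Definition.** *A **formal immersion** of a complex manifold $X$ in $\mathbf C^q$ is a continuous map $TX\to\mathbf C^q$ which is complex linear and injective on each fiber. An **embedding** is an injective holomorphic immersion, not necessarily proper.*

**1.2 Theorem.** *Let $X$ be a Stein manifold of dimension $n$, and let $q>n$, $q\ge3$. The following are equivalent:*

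*(a) $X$ has a formal immersion in $\mathbf C^q$;*

*(b) $X$ has an embedding in $\mathbf C^q$;*

*(c) there are $f_1,\dots,f_q\in\mathcal O(X)$ such that the polynomials in these functions are dense in $\mathcal O(X)$.*

**1.3 Theorem.** *If a Stein manifold of dimension $n$ has a formal immersion in $\mathbf C^p$, where $p>n$ and $p\ge3$, then it has a proper holomorphic embedding in $\mathbf C^{p+1}$.*

**1.4 Corollary.** *Let $X$ be a Stein manifold of dimension $n\ge2$.*

*(i) If $TX$ is trivial, then $X$ embeds in $\mathbf C^{n+1}$ and embeds properly in $\mathbf C^{n+2}$. This applies to every contractible Stein manifold and to every pseudoconvex domain in $\mathbf C^n$.*

*(ii) If $TX$ is not trivial, and $p$ is the least dimension of a formal immersion, then the least dimension of an embedding is $p$, and that of a proper embedding is $p$ or $p+1$.*

*(iii) In all cases $X$ embeds in $\mathbf C^{[3n/2]}$ and embeds properly in $\mathbf C^{[3n/2]+1}$.*

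Parts (i) and (ii) are immediate. Part (iii) follows since $X$ has the homotopy type of an $n$-complex, and the space of $n$-frames in $\mathbf C^q$ is $2(q-n)$-connected.

*Example.* The extra dimension in theorem 1.3 cannot be dropped. The complement of a smooth conic in the projective plane embeds in $\mathbf C^3$ by (iii). Its first Chern class is nonzero, so it is not a closed hypersurface of $\mathbf C^3$ [For].

We recall what was known. Gromov and Eliashberg [GE] proved the h-principle for holomorphic *immersions* of positive codimension. Proper embeddings in $\mathbf C^{[3n/2]+1}$ are due to Eliashberg and Gromov [EG] and Schürmann [Sch]. Forster [For] had shown that this bound is optimal for the class of all Stein $n$-manifolds.

The method of [EG] and [Sch] fixes $n$ components of the map and separates the points of their fibers by the remaining ones. The obstructions then depend on the fixed components, and one knows that they vanish only when $q>3n/2$. We know of no better earlier bound for parallelizable manifolds, or even for the ball. The recent local criteria for the Oka property [ADG] concern arbitrary holomorphic maps and give no control of double points.

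Two questions are *not* settled here: proper embeddings of codimension one, and Forster's conjecture on Riemann surfaces in $\mathbf C^2$.

We now outline the proofs. We use the bump method twice, once in $X$ and once in the target, with bumps cut off by a real hyperplane $\{\operatorname{Re}z_1=0\}$.

In $X$ the problem is to keep a new bump away from the part which is already embedded. Over the hyperplane we separate the two by an automorphism preserving $z_1$, and then remove the bump by a shear. This needs polynomial convexity, which is generic in positive codimension.

In the target we start from a *smooth* proper embedding and push its non-holomorphic part out of larger and larger sets. That part has real codimension at least four. The main point is proposition 5.3, which shows by induction on dimension that such sets can be pushed away although they are not polynomially convex.

Several ideas are borrowed. Fibered automorphisms were used to avoid polynomially convex sets by Kusakabe [Kus] and by Forstnerič and Wold [FW]. Pushing a boundary to infinity by automorphisms is Wold's method for curves [Wol]. The walls and cells in sect. 5 resemble those of Alarcón and Forstnerič [AF]. The perturbation argument in sect. 6 is a variant of the results of Løw and Wold [LW].

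Section 2 collects the tools. In sect. 3 we extend embeddings across bumps. In sect. 4 we treat critical points and prove theorem 1.2. Section 5 contains the pushing argument, and sect. 6 the proof of theorem 1.3.

## 2. Flat steps and polynomial hulls.

The word *convex* alone has its linear meaning, and *hull* means polynomial hull. We use the following standard facts.

* The hull depends upper semicontinuously on the compact set.
* A function plurisubharmonic near the hull of $K$ has the same maximum on the hull as on $K$.
* A compact set in $I\times\mathbf C^m$, with $I\subset\mathbf C$ a segment, is polynomially convex if its slices are.
* Let $W$ be polynomially convex, and let $\Sigma$ be a closed subvariety of a neighborhood of the hull of a compact set $K\subset W\cup\Sigma$. Then the hull lies in $W\cup\Sigma$. (Multiply a function vanishing on $\Sigma$ by powers of a polynomial that is small on $W$.)

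We also need the following known results.

**(A)** [ALe], [FRo], [Kut]. Let $\phi_t$ be a smooth isotopy of injective holomorphic maps near a compact set $K\subset\mathbf C^q$, $q\ge2$, with $\phi_0=\mathrm{id}$ and all $\phi_t(K)$ polynomially convex. Then $\phi_1$ is a uniform limit near $K$ of automorphisms. If $q\ge3$ and the $\phi_t$ preserve $z_1$, the automorphisms can be chosen to preserve $z_1$. For convex $K$, any injective holomorphic map near $K$ with polynomially convex image of $K$ is a limit of automorphisms.

**(B)** [FRi]. Let $Y$ be Stein with $\dim Y<q$, let $C\subset Y$ be $\mathcal O(Y)$-convex, and let $D\subset\mathbf C^q$ be a closed ball. Every holomorphic map from a neighborhood of $C$ to $\mathbf C^q\setminus D$ is a uniform limit on $C$ of proper holomorphic maps $Y\to\mathbf C^q$ which omit $D$.

**(C)** [Fo2, sect. 3.11]. Let $\rho$ be a strongly plurisubharmonic Morse exhaustion function on a Stein manifold, in quadratic normal form near its critical points, with at most one such point on each level. Let $c$ be a critical value and $a'<c$. Then there are numbers $a\in(a',c)$ and $b>c$, a totally real disc $T$ attached to $K=\{\rho\le a\}$, and a strongly plurisubharmonic exhaustion $\tau$, such that
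$$\{\rho\le a'\}\subset\{\tau\le0\}\subset K\cup T .$$
Moreover, $\tau$ has no critical values in an interval $(0,s]$ with $\{\rho\le b\}\subset\{\tau\le s\}$. The set $K\cup T$ is holomorphically convex, and remains so if $a$ is slightly increased. All exhaustions $\rho$ below are of this kind.

**(D)** [Fo2, sect. 3.8]. Let $K\cup T$ be as in (C). A smooth map to $\mathbf C^q$ which is holomorphic near $K$ and $\bar\partial$-flat to order $r$ along $T$ can be approximated by holomorphic maps. The approximation is uniform on a fixed neighborhood of $K$, and holds with derivatives up to order $r$ at the points of $T$.

**(E)** [Fo1]. The complement of a polynomially convex compact set in $\mathbf C^m$, $m\ge2$, is $(m-1)$-connected.

**(F)** [DFW]. Let $W\subset\mathbf C^q$, $q\ge2$, be a smoothly bounded, strongly pseudoconvex, polynomially convex compact domain, and let $x\in bW$. Then an automorphism of $\mathbf C^q$ takes $W$ into a closed ball so that only $x$ goes to the boundary sphere. (If $W$ is disconnected, first join its components by thin handles away from $x$.)

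**2.1 Definition.** *A pair $K\subset K'$ of holomorphically convex compact sets in a Stein manifold is a **flat step** if there are $\delta>0$ and holomorphic coordinates $z$ on a Runge open set $U$, with convex range, such that*
$$B=\{x\in K'\cap U:\operatorname{Re}z_1(x)\ge-\delta\}$$
*is compact and convex, and $K=K'\setminus\{x\in B:\operatorname{Re}z_1(x)>0\}$. In $\mathbf C^q$ the step is **exposed** if $U=\mathbf C^q$ and $z$ is an automorphism.*

**2.2 Lemma.** *Suppose that a strongly plurisubharmonic exhaustion $\rho$ has no critical values in $[a,b]$. There is a chain $\{\rho\le a\}=D_0\subset\dots\subset D_N=\{\rho\le b\}$ of holomorphically convex compact sets with the following property. For every neighborhood $V$ of $D_k$, the set $D_{k+1}$ is reached by finitely many flat steps from a set lying between $D_k$ and $V$. The sets $B$ can be taken disjoint from a given compact subset of $\{\rho<a\}$. In $\mathbf C^q$ the steps can be taken exposed.*

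*Proof.* Let $\rho(x)=s\in[a,b]$. Choose coordinates on a small Runge ball $U$ around $x$ in which $\{\rho\le s\}$ is strongly convex at $x$, lies in $\{\operatorname{Re}z_1\le0\}$, and touches the hyperplane only at $x$. In $\mathbf C^q$ we use (F) and take $U=\mathbf C^q$. For small $\delta$ the inequality $\operatorname{Re}z_1\ge-\delta$ cuts off a compact convex cap.

There is a neighborhood $U_x$ of $x$ such that the following holds for all domains $D\subset D'$ which are $\mathcal C^2$-close to $\{\rho\le s\}$. Their caps are compact and convex. Each point of $U_x\cap(D'\setminus D)$ lies in an open half-space whose closure misses $D\cap U$ and meets $D'\cap U$ only where $\operatorname{Re}z_1>-\delta$.

Cover $\{\rho=s\}$ by finitely many sets $U_x$. Subtract from $\rho$, one at a time, small multiples of the members of a subordinate partition of unity. This joins any two sublevel sets near the level $s$ by a chain in which consecutive members $D\subset D'$ differ only inside one $U_x$. By compactness we get a chain from $a$ to $b$.

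Given $V\supset D$, cover $D'\setminus V$ by finitely many of the above half-spaces. Remove them from $D'$, and put them back one at a time. These are flat steps. ♠

**2.3 Lemma.** *Let $Y$ be Stein with $\dim Y<q$, let $C\subset Y$ be $\mathcal O(Y)$-convex, and let $g$ be a holomorphic map from a neighborhood of $C$ to $\mathbf C^q$. Let $W\subset\mathbf C^q$ be polynomially convex, possibly empty, and let $N$ be a neighborhood of $W\cup g(C)$. Then $g$ is a uniform limit on $C$ of holomorphic maps $g':Y\to\mathbf C^q$ such that the hull of $W\cup g'(C)$ lies in $N$.*

*Proof.* All the hulls lie in a fixed ball. Cover the part of this ball outside $N$ by closed balls $D_1,\dots,D_r$ which miss $W\cup g(C)$. By (B) we approximate $g$ by a proper map $g_1$ omitting $D_1$. Its image is a closed subvariety, so the hull of $W\cup g_1(C)$ lies in $W\cup g_1(Y)$ and misses $D_1$. This persists under small perturbations of $g_1$. We now treat $D_2,\dots,D_r$ in turn. ♠

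**2.4 Lemma.** *Let $X$ be Stein with $\dim X<q$, and let $F$ be an embedding of a neighborhood of an $\mathcal O(X)$-convex set $K$ in $\mathbf C^q$. Let $W$ be polynomially convex, with $F^{-1}(W)\subset\operatorname{int}K$. Then $F$ is a uniform limit near $K$ of embeddings $F'$ such that $W\cup F'(K)$ is polynomially convex, and so is $F'(C)$ for each $\mathcal O(X)$-convex set $C\subset K$.*

*Proof.* Choose $\mathcal O(X)$-convex sets $K\Subset K_1\Subset K_2$ in the domain of $F$. Choose a continuous plurisubharmonic function $\sigma\ge0$ on $X$ with zero set $K$, and a holomorphic retraction $r$ of a neighborhood of $F(K_2)$ onto the image of $F$. The function $u=\sigma\circ F^{-1}\circ r$, extended by zero near $W$, is plurisubharmonic in a neighborhood $N$ of $W\cup F(K_2)$.

By lemma 2.3 there is $F'$ close to $F$ on $K_2$ such that the hull $H$ of $W\cup F'(K)$ lies in $N$. It is an embedding near $K_1$. The maximum principle for $u$ shows that $H$ misses $F'(bK_1)$. Hence $\Sigma=F'(\operatorname{int}K_1)$ is a closed submanifold near $H$, and $H\subset W\cup\Sigma$.

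The function made from $F'$ in the same way as $u$ is therefore plurisubharmonic near $H$. It vanishes on $H$, so $H=W\cup F'(K)$. The hull of $F'(C)$ lies in $H$, hence in $\Sigma$. We conclude in the same way, using a function with zero set $C$. ♠

## 3. Extending embeddings across flat steps.

In this section and the next, $X$ is a Stein manifold of dimension $n<q$, and $q\ge3$.

**3.1 Lemma.** *Let $I\subset\mathbf C$ be a compact segment. Let $P,R\subset I\times\mathbf C^{q-1}$ be disjoint compact sets, with $P$ convex and $P\cup R$ polynomially convex. Then there is an automorphism $\Theta$ preserving $z_1$ such that $\operatorname{Re}z_2<0$ on $\Theta(P)$ and $\operatorname{Re}z_2>0$ on $\Theta(R)$.*

*Proof.* We denote slices by subscripts. The convex set $P$ contains the graph of an affine map $p_0$ over its projection $I_0\subset I$. We claim that $p_0$ is homotopic, through maps with $p_t(c)\notin R_c$, to a constant $p_1$ whose $z_2$-coordinate has very negative real part.

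Take a ball containing all $R_c$. By (E), each $p_0(c)$ can be joined to the exterior of this ball by a path missing $R_c$, and this path also serves for nearby values of $c$. So finitely many paths suffice. Where two of them must be compared, they are homotopic with the end point remaining outside the ball, since $\mathbf C^{q-1}\setminus R_c$ is simply connected. The homotopy again serves for nearby $c$. This moves $p_0$ to the exterior of the ball, and the claim follows. We may assume that $p_t$ is polynomial in $c$ and smooth in $t$.

Keep a neighborhood of $R$ fixed. Contract the slices of $P$ towards $p_0(c)$ until they are very small, and then translate them by $p_t(c)-p_0(c)$. During the contraction, the union of $R_c$ with the moving slice is polynomially convex, since the slice is a convex subset of $P_c$. During the translation the same is true if the slices are small enough. Indeed, $R_c\cup\{p_t(c)\}$ has a polynomially convex neighborhood consisting of two disjoint parts, and $(c,t)$ ranges over a compact set.

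Thus (A) applies to this isotopy. We follow the resulting automorphism by a translation in $z_2$. ♠

**3.2 Proposition.** *Let $K\subset K'=K\cup B$ be a flat step in $X$, and let $F$ be an embedding of a neighborhood of $K$ in $\mathbf C^q$. Let $W$ be polynomially convex, with $F^{-1}(W)\subset(\operatorname{int}K)\setminus B$. Then $F$ is a uniform limit on $K$ of embeddings $F'$ of neighborhoods of $K'$ such that $F'(B)\cap W=\emptyset$.*

*Proof.* Normalize $\delta=1$. Put $C=K\cap B$ and $\iota(x)=(z(x),0)\in\mathbf C^q$. By lemma 2.4 we may assume that $W\cup F(K)$ and $F(C)$ are polynomially convex.

*Step 1: an immersion.* Extend $F\circ\iota^{-1}$ to a biholomorphic map $\Phi$ of a neighborhood of $\iota(C)$ in $\mathbf C^q$. Choose a thin compact convex neighborhood $N$ of $\iota(C)$. Then $\Phi(N)$ is polynomially convex and misses $W$. Also, $F(K)$ meets $\Phi(bN)$ only in $\Phi(\{\operatorname{Re}z_1<-1/2\})$. Choose a polynomially convex neighborhood $Q$ of $W\cup F(K)$ which has this last property too. Finally, choose a compact convex neighborhood $P\subset\operatorname{int}N$ of $\iota(C)$ and a small $\eta>0$ such that
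$$\Phi(P)\subset\operatorname{int}Q,\qquad \iota(B\cap\{\operatorname{Re}z_1\le3\eta\})\subset\operatorname{int}P .$$

By (A) there is an automorphism $\Lambda$ which is as close as we like to $\Phi^{-1}$ near $\Phi(N)$. The sets $(K,B)$ form a Cartan pair. Apply the gluing result [FP, proposition 5.2] to
$$\psi(x,u)=\Lambda(F(x)+u)-\iota(x),\qquad \psi_0(x,u)=\Phi^{-1}(F(x)+u)-\iota(x).$$
It gives holomorphic maps $\alpha$ and $\beta$, on fixed neighborhoods of $K$ and $B$, with $\psi(x,\alpha(x))=\beta(x)$ near $C$. They tend to zero as $\psi\to\psi_0$. Hence
$$G=\Lambda\circ(F+\alpha)\ \text{ near }K,\qquad G=\iota+\beta\ \text{ near }B$$
defines a holomorphic map near $K'$. Put
$$R=\bigl(\Lambda(Q)\setminus\Lambda(\Phi(N))\bigr)\cap\{\operatorname{Re}z_1\ge-1/4\}.$$
If $\Lambda$ is close enough to $\Phi^{-1}$, the following hold.

(i) $G$ is an embedding near $K$ and near $B$, and $G(K)\subset\operatorname{int}\Lambda(Q)$.

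(ii) $|G-\iota|<\eta/2$ on $B$, and $G(x)\in\operatorname{int}P$ for $x\in B$ with $\operatorname{Re}G_1(x)\le2\eta$.

(iii) The polynomially convex set $\Lambda(Q)\cap\{\operatorname{Re}z_1\ge-1/4\}$ is the disjoint union of two compact sets. One is $R$, and the other contains $P\cap\{\operatorname{Re}z_1\ge-1/4\}$.

(iv) If $x\in K\setminus B$ and $\operatorname{Re}G_1(x)\ge-1/4$, then $G(x)\in R$.

We fix $\Lambda$ and $G$ from now on.

*Step 2: removing the double points.* By (iii), lemma 3.1 applies to the parts of $P$ and $R$ over the line $\operatorname{Re}z_1=\eta$. By compactness, the resulting automorphism $\Theta$ separates $P$ from $R$, by the sign of $\operatorname{Re}z_2$, over a strip $|\operatorname{Re}z_1-\eta|\le\eta'$, where $0<\eta'<\eta/2$.

Take a large disc in the $z_1$-plane. By Runge's theorem there is a polynomial $h$ which on this disc is very small for $\operatorname{Re}z_1\le\eta-\eta'$ and very large for $\operatorname{Re}z_1\ge\eta+\eta'$. Then $h\circ G_1$ is very small on a fixed neighborhood of $C$. By [FP, lemma 2.4] there is a holomorphic function $u$ near $K'$ such that $u$ is very small on a fixed neighborhood of $K$, and $b=u-h\circ G_1$ is very small on a fixed neighborhood of $B$. Set
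$$H=\Theta\circ G+u\,e_3 .$$

Near $K$ this is a small perturbation of $\Theta\circ G$. Near $B$ it is the embedding $\Theta\circ G+b\,e_3$, followed by the shear $z\mapsto z+h(z_1)e_3$. So $H$ is an embedding near each of the two sets, and $H_1=G_1$.

We claim that $H(B)$ misses $\Theta(R)$. Where $\operatorname{Re}G_1\le\eta-\eta'$, the values of $H$ lie in $\Theta(P)$. Over the strip they have $\operatorname{Re}z_2<0$. To the right of the strip their third coordinate is too large. This proves the claim.

Suppose that $H(x)=H(y)$ with $x\in K\setminus B$ and $y\in B\setminus K$. Then $\operatorname{Re}G_1(x)=\operatorname{Re}G_1(y)>-1/4$, so $G(x)\in R$ by (iv). As $u$ is small on $K$, properties (i) and (iii) give $H(x)\in\Theta(R)$. This contradicts the claim. Hence $H$ is injective on $K'$, and so is an embedding near $K'$.

The part of $\Lambda(W)$ in $\{\operatorname{Re}z_1\ge-1/4\}$ lies in $R$, and $\Lambda(W)$ misses $P$. Thus $F'=\Lambda^{-1}\circ\Theta^{-1}\circ H$ has the required properties. ♠

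Together with lemma 2.2 this gives the following.

**3.3 Corollary.** *Suppose that $\rho$ has no critical values in $[a,b]$. Let $F$ be an embedding near $\{\rho\le a\}$, and let $W$ be polynomially convex with $F^{-1}(W)\subset\{\rho<a\}$. Then $F$ is a uniform limit on $\{\rho\le a\}$ of embeddings $G$ of neighborhoods of $\{\rho\le b\}$ for which $G^{-1}(W)$ lies in a given neighborhood of $F^{-1}(W)$.*

## 4. Handles, and the proof of theorem 1.2.

**4.1 Definition.** *A smooth immersion $F:S\to\mathbf C^q$ of a complex manifold is **formally holomorphic relative to** a compact set $K$ if it is holomorphic near $K$, and $dF$ can be deformed to a formal immersion through fiberwise injective real linear maps, without change over a neighborhood of $K$.*

The cokernel of this formal immersion is the *formal normal bundle*. None of our constructions changes its isomorphism class. The next lemma is a standard consequence of Gromov's h-principle for totally real embeddings.

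**4.2 Lemma.** *Let $K\cup T\subset S$ be as in (C), with $\dim S\le q$. Let $F:S\to\mathbf C^q$ be a smooth injective immersion, formally holomorphic relative to $K$. Then there is a compactly supported diffeotopy $\Theta_t$ of $\mathbf C^q$, with $\Theta_0=\mathrm{id}$, such that $\Theta_1\circ F$ is formally holomorphic relative to $K\cup T$. We can make $\Theta_1\circ F$ uniformly close to $F$ on $T$ and on a fixed neighborhood of $K$. We can also make all $\Theta_t$ $\mathcal C^1$-close to the identity on a given compact set which misses $F(T)$.*

*Proof.* Restricted to the tangent bundle of $T$, the formal homotopy takes $d(F|_T)$ to a totally real monomorphism. By the h-principle ([Gro]; [CE, sect. 7.8]) there is a $\mathcal C^0$-small isotopy of $F|_T$, fixed near $K$, to a totally real embedding, whose differentials represent the same class of homotopies. Extend it to an ambient isotopy supported near the moving part of $F(T)$.

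Restriction to the tangent bundle of $T$ is a fibration, both from real monomorphisms of $TS|_T$ to real monomorphisms, and from complex monomorphisms to totally real ones. So the formal homotopy can now be made constant on the tangent bundle of $T$. By uniqueness of tubular neighborhoods, its restriction over $T$ is then induced by an ambient isotopy which fixes $F(T)$ and is supported near it.

After this, $dF$ is complex linear along $T$ and the formal homotopy is constant there. A $\mathcal C^1$-small change makes $F$ $\bar\partial$-flat along $T$. Approximate it by a holomorphic map, using (D). The segment between the two maps is an isotopy of embeddings of a neighborhood of $K\cup T$. It extends to an ambient isotopy which is $\mathcal C^1$-small outside a small neighborhood of $F(T)$. ♠

*Proof of theorem 1.2.* Functions as in (c) separate points and tangent vectors, so (c) implies (b). Clearly (b) implies (a).

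Assume (a), and choose an exhaustion $\rho$. We construct embeddings $F$ near larger and larger sublevel sets, each approximating the preceding one, such that $dF$ extends to a formal immersion of $X$. Across a noncritical interval we use corollary 3.3. The condition on $dF$ is preserved, since the larger sublevel set deformation retracts onto the smaller.

At a critical level take $K\cup T$ from (C). Take slightly larger sublevel sets $K\Subset K_1\Subset K_2$ near which $F$ is an embedding. By lemma 2.4 we may assume that $F(K_1)$ is polynomially convex. By (E), $F$ extends continuously from $K_2$ over $T$ so that $F(T\setminus K_1)$ misses $F(K_1)$.

The Smale–Hirsch theorem replaces this extension by a nearby smooth immersion of a neighborhood of $K_1\cup T$. It agrees with $F$ near $K_1$, and its differential is homotopic, relative to $K_1$, to our formal immersion. As $\dim T\le n<q$, a generic such map is injective on $K_1\cup T$, hence near it. Lemma 4.2 makes it holomorphic near $K\cup T$. Corollary 3.3, applied to $\tau$, then takes us past the critical level.

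We obtain embeddings $F_j$ near $\mathcal O(X)$-convex sets $X_j$ which exhaust $X$, with $F_{j+1}$ as close to $F_j$ on $X_j$ as we wish. By lemma 2.4 we may assume at each stage that $F_j(X_j)$ is polynomially convex. By the Oka–Weil theorem, the first $j$ members of a dense sequence in $\mathcal O(X)$ are then within less than $1/j$ of polynomials in $F_j$ on $X_j$. If the later approximations are close enough, these inequalities hold for $\lim F_j$. This proves (c). ♠

For theorem 1.3 we need a version which keeps track of the isotopy class.

**4.3 Proposition.** *Let $K\subset K'$ be $\mathcal O(X)$-convex sets. Let $F:X\to\mathbf C^q$ be a proper smooth embedding, formally holomorphic relative to $K$, and let $W$ be polynomially convex with $F^{-1}(W)\subset\operatorname{int}K$. Then there is a compactly supported diffeotopy $\Theta_t$ with $\Theta_0=\mathrm{id}$ such that $\Theta_1\circ F$ is formally holomorphic relative to $K'$. We can make all $\Theta_t$ $\mathcal C^1$-close to the identity on a fixed neighborhood of $W$, and $\Theta_1\circ F$ close to $F$ on $K$.*

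*Proof.* Enlarge $W$ slightly. Choose $\rho$ with $K\subset\{\rho<0\}$ such that $F$ is formally holomorphic relative to $\{\rho\le0\}$. Critical levels are handled by lemma 4.2 and (C).

For a noncritical interval $[a,b]$, let $G$ be given by corollary 3.3. Choose $a''<a'<a$ close to $a$. A small diffeotopy of $\mathbf C^q$ makes $F$ equal to $G$ on $\{\rho\le a'\}$. Let $\kappa_t$ be an isotopy which compresses a neighborhood of $\{\rho\le b\}$ into $\{\rho<a'\}$ and is fixed on $\{\rho\le a''\}$.

The maps $F\circ\kappa_t$, followed by $G\circ\kappa_{1-t}$, form an isotopy of embeddings from $F$ to $G$. Its moving part misses $W\cup F(K)$, so it extends to a diffeotopy supported away from this set. The new map is holomorphic near $\{\rho\le b\}$ and formally holomorphic relative to $\{\rho\le a''\}$. The first set deformation retracts onto the second, so the map is formally holomorphic relative to $\{\rho\le b\}$. ♠

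## 5. Pushing thin sets away.

**5.1 Definition.** *A compact set $E\subset\mathbf C^m$ is **thin** if it lies in a countable union of smooth submanifolds of real dimension at most $2m-4$. For $m=1$ this means that $E$ is empty. A **translation flow** is a flow, with complex time, that is conjugate by an automorphism of $\mathbf C^m$ to $z\mapsto z+te_1$.*

The orbits of a translation flow are the fibers of a holomorphic map $\pi:\mathbf C^m\to\mathbf C^{m-1}$. So the condition that no orbit meets both of two given compact sets is stable under small perturbations of the sets.

**5.2 Lemma.** *Let $E\subset\mathbf C^m$ be thin, $m\ge2$. For almost every linear function $\ell$ the following holds for almost every $s\in\mathbf R$: all slices $E\cap\{\ell=c\}$ with $\operatorname{Re}c=s$ are thin in $\mathbf C^{m-1}$.*

*Proof.* A countable set is missed by almost all hyperplanes $\operatorname{Re}\ell=s$. This settles the case $m=2$. Let $M$ be one of the submanifolds, of positive dimension.

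The triples $(x,\vartheta,\ell)$ with $\operatorname{Re}(e^{i\vartheta}\ell)=0$ on $T_xM$ form a manifold of dimension $2m+1$. By Sard's theorem, for almost every $\ell$ the critical set of $\ell|_M$ is a smooth image of a one-dimensional manifold. For almost every $s$, this image meets $\{\operatorname{Re}\ell=s\}$ in a countable set. Away from the critical set, the fibers of $\ell|_M$ are manifolds of dimension $\dim M-2$. ♠

**5.3 Proposition.** *Let $E\subset\mathbf C^m$ be thin.*

*(a) If $P$ is a compact convex set disjoint from $E$, there is a translation flow no orbit of which meets both $P$ and $E$.*

*(b) Let $m\ge2$, let $Q$ be compact, and let $\ell$ be a nonconstant complex affine function. Assume that $E$ misses $Q_-=Q\cap\{\operatorname{Re}\ell\le0\}$ and the convex hull of $Q\cap\{\operatorname{Re}\ell=0\}$. Then there is an automorphism $\theta$ with $\theta(Q)\cap E=\emptyset$, such that $\theta$ and $\theta^{-1}$ are arbitrarily close to the identity on $Q_-$. It preserves an affine function arbitrarily close to $\ell$. It can be chosen to preserve $\ell$ if $\ell$ satisfies the conclusion of lemma 5.2.*

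*Proof.* Statement (a) is trivial for $m=1$. We show that (a) in dimension $m-1$ implies (b) in dimension $m$, and that this implies (a) in dimension $m$.

*Proof of (b).* The hypotheses are stable under small changes of $\ell$. By lemma 5.2 we may move the hyperplane slightly outward and assume that all slices of $E$ over $\operatorname{Re}\ell=0$ are thin. Write points as $(c,w)$ with $c=\ell$, and denote slices by $E_c$, $Q_c$. Choose a closed square $\Delta$ centered at $0$ and a closed ball $\Omega\subset\mathbf C^{m-1}$ such that $Q\cup E\subset\operatorname{int}(\Delta\times\Omega)$. Let $\Delta_-$ be the left half of $\Delta$, and $I=\Delta\cap i\mathbf R$.

If $m=2$, then $E$ has no points over a strip $|\operatorname{Re}c|\le\eta$. We take $\theta(c,w)=(c,w+h(c))$, where the polynomial $h$ is small on $\Delta_-$ and large on $\Delta\cap\{\operatorname{Re}c\ge\eta\}$.

Let $m\ge3$. Call a translation flow on $\mathbf C^{m-1}$ *safe* for a set $A$ at $c$ if none of its orbits meets both $A$ and $E_c$.

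*Step 1: flows.* For $c\in I$, the slice $Q_c$ lies in the interior of a compact convex set which misses $E_c$. By the induction hypothesis some flow is safe for this set at $c$. By compactness we can divide $I$ into segments $I_1,\dots,I_N$, and choose compact convex sets $D_i$ and translation flows $\phi_i^t$, such that for all $c$ near $I_i$:
$$Q_c\subset\operatorname{int}D_i,\qquad \phi_i\text{ is safe for }D_i\text{ at }c .$$
The *cell* $R_i$ is the closed rectangle in $\Delta$ lying to the right of $I_i$. Its two horizontal sides are *walls*.

*Step 2: walls.* Consider the wall between $R_i$ and $R_{i+1}$, starting at $c_0\in I$. (For the two outermost walls use the same flow twice.) Let $S$ be the set of points for which both flows are safe at $c_0$. It contains $D_i\cap D_{i+1}$. Its complement is the union of the orbits through $E_{c_0}$, which is closed and of real codimension at least two. So $S$ is open and connected.

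There is a point $w_1$ whose orbits under both flows miss $\Omega$. To see this, let $\pi_i,\pi_{i+1}$ be the orbit maps; we need a point where both are large. If $\pi_{i+1}$ is nonconstant on some fiber of $\pi_i$ on which $|\pi_i|$ is large, Liouville's theorem gives such a point. Otherwise the identity theorem gives $\pi_{i+1}=g\circ\pi_i$ with $g$ entire and nonconstant, and again such a point exists.

We define maps $a_c(w)=\lambda(c)w+\mu(c)$ along the wall, with $\lambda>0$ and $a_{c_0}=\mathrm{id}$. On a short initial part of the wall we first contract towards a point of $Q_{c_0}$ until the image of $\Omega$ is very small. We then translate this image along a path in $S$ to $w_1$. On the rest of the wall $a_c$ is constant. (If $Q_{c_0}$ is empty, start from any point of $S$.) If the initial part is short enough, both flows are safe for $a_c(Q_c)$ at every point $c$ of the wall.

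Do this on every wall, and put $a_c=\mathrm{id}$ on $\Delta_-$. By Mergelyan's theorem we can approximate $\log\lambda$ and $\mu$ by polynomials on the union of $\Delta_-$ and the walls. We get an automorphism $(c,w)\mapsto(c,a_c(w))$, close to the identity on $\Delta_-\times\Omega$. For each $i$, the flow $\phi_i$ is safe for $a_c(Q_c)$ at all points $c$ of the set $J_i$ consisting of $I_i$ and the two walls of $R_i$.

*Step 3: cells.* Safety is an open condition. So there is a closed rectangle $R_i'\subset R_i\setminus J_i$, reaching the right side of $\Delta$, such that $\phi_i$ is safe for $a_c(Q_c)$ at all $c$ in the closure of $R_i\setminus R_i'$.

The sets $a_c(Q_c)$, $c\in\Delta$, lie in a fixed compact set. Choose $t_i$ so large that $\phi_i^t$ takes a neighborhood of this set out of $\Omega$ whenever $|t-t_i|\le1$. By Runge's theorem there is a polynomial $h_i$ which is close to $t_i$ on $R_i'$ and close to $0$ on the closure of $\Delta\setminus R_i$. Put
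$$\theta(c,w)=\bigl(c,\ \phi_N^{h_N(c)}\circ\dots\circ\phi_1^{h_1(c)}\circ a_c(w)\bigr).$$

We choose $h_1,\dots,h_N$ in this order, each with a precision depending on the preceding ones. Over $R_i$, the factors before the $i$-th then move $a_c(Q_c)$ so little that the above properties persist. The $i$-th factor takes the result to a set missing $E_c$: by safety if $c\notin R_i'$, and by the choice of $t_i$ if $c\in R_i'$. The later factors move that set too little to make it meet $E_c$.

Over $\Delta_-$ the map $\theta$ is close to the identity on $\Delta_-\times\Omega$, and $Q_-$ misses $E$. This proves (b).

*Proof of (a).* Choose a compact convex polyhedron $P_0$ which contains $P$ in its interior and misses $E$. Remove its faces one at a time, inside a very large cube. At each step apply (b) and replace $E$ by $\theta^{-1}(E)$. We get an automorphism which takes $P$ into $\operatorname{int}P_0$ and $E$ out of the cube.

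Choose unitary coordinates such that $z_1$ and $iz_1$ satisfy lemma 5.2 for the new set $E$. Choose a rectangle $\Delta$ and a convex set $P'$ such that $\Delta\times P'$ contains $P_0$ and lies in the cube. Apply (b) four more times, once for each side of $\Delta$, with automorphisms preserving $z_1$, until the rectangle contains $z_1(E)$. The image of $P$ now lies in $\mathbf C\times P'$, and the image of $E$ misses this cylinder. The translations in the $z_1$-direction give the required flow. ♠

## 6. Proper embeddings.

Let $X$ and $p$ be as in theorem 1.3, and put $q=p+1\ge n+2$. Let $f:X\to\mathbf C^p$ be given by theorem 1.2(c), and let $\nu$ be its normal bundle. By (c), $f$ takes $\mathcal O(X)$-convex sets to polynomially convex sets.

Choose a smooth exhaustion function $\rho_0\ge0$ on $X$. Then $F_0=(f,\rho_0):X\to\mathbf C^q$ is a proper smooth embedding. Its differential is homotopic to the formal immersion $(df,0)$, whose cokernel is $\nu\oplus\mathbf C$. Rescaling the first $p$ coordinates by a function of the last one, we can move $F_0(X)$ by a diffeomorphism of $\mathbf C^q$ into a tube of radius one around a ray.

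We only consider maps $F=\psi\circ F_0$, with $\psi$ an orientation preserving diffeomorphism of $\mathbf C^q$.

**6.1 Definition.** *Such a map $F$ is **holomorphic over** a compact set $W\subset\mathbf C^q$ if there is an $\mathcal O(X)$-convex set $K$ with $F^{-1}(W)\subset\operatorname{int}K$ such that $F$ is formally holomorphic relative to $K$, with formal normal bundle $\nu\oplus\mathbf C$.*

Then $F$ is also holomorphic over a neighborhood of $W$. The map $F_0$ is holomorphic over the empty set.

**6.2 Proposition.** *If $F$ is holomorphic over a polynomially convex set $W$, and $L$ is a closed ball, there is an orientation preserving diffeomorphism $\Theta$, arbitrarily close to the identity on $W$, such that $\Theta\circ F$ is holomorphic over $L$.*

*Proof.* Choose an exhaustion $\rho$ of $\mathbf C^q$ with $W\subset\{\rho<0\}$ such that $F$ is holomorphic over $\{\rho\le0\}$. By lemma 2.2 and (C), it suffices to cross an exposed flat step and to attach a disc. Each time we use a diffeomorphism which is close to the identity on the set reached so far.

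**The case of an exposed flat step** $Q_-\subset Q$. We work in the coordinates of the step. Let $K$ be as in definition 6.1 for $Q_-$.

We first put the end of $F(X)$ in a good position. There is an orientation preserving diffeomorphism $g$ taking $F(X)$ into a tube around a ray on which $\operatorname{Re}z_1\to+\infty$. Let $g_1$ be a compactly supported diffeomorphism which equals $g$ on a ball centered at $0$ containing a neighborhood of $Q\cup F(K)$. Then $\chi=g_1^{-1}\circ g$ is the identity on the ball and equals $g$ near infinity. The maps $t^{-1}\chi(tz)$ join $\chi$ to the identity relative to the ball. So we may replace $F$ by $\chi\circ F$.

Now there is a compact set $E\subset F(X\setminus\operatorname{int}K)$ which contains every point of $F(X\setminus\operatorname{int}K)$ lying in $\ell^{-1}(\ell(Q))$, for all affine functions $\ell$ close to $z_1$. It is thin, because $2n\le2q-4$. It misses $Q_-$, and $Q\cap\{\operatorname{Re}z_1=0\}$ is convex.

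Let $\theta$ be given by proposition 5.3(b). Since $\theta$ preserves a function $\ell$ close to $z_1$, the set $\theta(Q)$ misses all of $F(X\setminus\operatorname{int}K)$. Thus $\theta^{-1}\circ F$ is holomorphic over $Q$, with the same $K$.

**The case of a disc.** We change notation: $W\cup T\subset\mathbf C^q$ is as in (C), and $F$ is holomorphic over $W$.

*Step 1: moving the disc.* Choose a ball $L'$ containing a neighborhood of $W\cup T$. Choose a large $\mathcal O(X)$-convex set $K_2$ with $F^{-1}(L')\subset\operatorname{int}K_2$. Proposition 4.3 gives a diffeotopy $\Theta_t$ such that $F_1=\Theta_1\circ F$ is formally holomorphic relative to $K_2$. The set $\Theta_1(L')$ misses $F_1(X\setminus\operatorname{int}K_2)$.

The $\Theta_t$ are $\mathcal C^1$-close to the identity near $W$. We correct them by a cutoff so that they equal the identity near $W$, without changing $\Theta_1(L')$. The corrected map $\Theta_1:\mathbf C^q\to\mathbf C^q$ is formally holomorphic relative to $W$, and we apply lemma 4.2 to it. We get a diffeomorphism $\theta$ which is formally holomorphic relative to $W\cup T$, is close to the identity near $W$, and satisfies
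$$F_1^{-1}\bigl(\theta(W\cup T)\bigr)\subset\operatorname{int}K_2 .\tag{6.1}$$

The map $\theta^{-1}\circ F_1$ is holomorphic near the set on the left. It remains to perturb $\theta$ so that this is also true near an $\mathcal O(X)$-convex set containing it.

*Step 2: transfer to $\mathbf C^p$.* Near $K_2$ the normal bundle of $F_1$ is topologically isomorphic to $\nu\oplus\mathbf C$. By Grauert's theorem it is holomorphically so. Using tubular neighborhoods we find an open set $V\subset\mathbf C^p$ containing $f(K_2)$, and an embedding $j:V\to\mathbf C^q$, with $j\circ f=F_1$ near $K_2$. Let $V_0\subset V$ be a polynomially convex neighborhood of $f(K_2)$.

After a small translation of $\theta$, the disc $\theta(T)$ is transverse to the hypersurface $j(V)$. Then $M=j^{-1}(\theta(T))$ is a totally real submanifold of dimension at most $q-2<p$.

The set $\theta(W)$ is polynomially convex, since $\theta$ is close to the identity near $W$. Choose polynomially convex neighborhoods $W_1\Subset W_2$ of it, with $\theta^{-1}$ holomorphic near $W_2$. Choose a sublevel set $W_*$ slightly larger than $W$, with $\theta(W_*)\Subset W_1$. The sets
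$$Q_0=V_0\cap j^{-1}(\theta(W)),\qquad Q=V_0\cap j^{-1}(W_2)$$
are polynomially convex. Let $U$ be a neighborhood of $Q_0$ with $j(U)\Subset\theta(\operatorname{int}W_*)$.

We need two plurisubharmonic functions. Let $\sigma\ge0$ be continuous and plurisubharmonic on $\mathbf C^q$, with zero set $W\cup T$. The first function is
$$u=\sigma\circ\theta^{-1}\circ j .$$
It is plurisubharmonic near the closure of a bounded neighborhood $N$ of $Q\cup(M\cap V_0)$. Its zero set in $V_0\cap\overline N$ is $Q_0\cup(M\cap V_0)$.

For the second, let $d$ be the squared distance from $M$, and let $\varphi\ge0$ be a smooth function supported in $U$ and equal to $1$ near $Q_0$. For small $\epsilon>0$ the function
$$v=\max(d-\epsilon\varphi,0)$$
is plurisubharmonic in a thin tube around $M$, and vanishes there near $Q_0$. Extended by zero near $Q_0$, it is plurisubharmonic in a neighborhood $N_0$ of $Q_0\cup(M\cap V_0)$. Its zero set lies in $U\cup M$. After shrinking $N_0$, the same construction works on $N_0$ for every submanifold $\mathcal C^3$-close to $M$.

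*Step 3: the perturbation.* Take a compact piece of $M$, lying in $N$ and slightly larger than $M\cap V_0$. After a small perturbation it is real analytic. It then has a basis of holomorphically convex neighborhoods in a Stein complexification, whose dimension is less than $p$. Lemma 2.3 gives an arbitrarily $\mathcal C^\infty$-small perturbation $M'$ of $M$ such that the hull of $Q\cup(M'\cap V_0)$ lies in $N$. Changes of $M'$ inside $j^{-1}(W_2)$ do not affect this. So we may assume that $M'=M$ near $j^{-1}(W_1)$.

Choose a small diffeomorphism $\kappa$ of $\mathbf C^q$ which is the identity near $W_1$, preserves the hypersurface, and takes $j(M)$ to $j(M')$ near $j(V_0)$. Extend $\kappa\circ\theta|_T$ to a map which is $\bar\partial$-flat along $T$, close to $\theta$, and equal to $\theta$ near $W_*$. Approximate it on $W_*\cup T$ by (D).

As in lemma 4.2, the approximation extends from a neighborhood of $W_*\cup T$ to a diffeomorphism $\theta'$ that is formally holomorphic relative to $W_*\cup T$. It still satisfies (6.1). By transversality, $M''=j^{-1}(\theta'(T))$ is as close to $M'$ as we like near $V_0$.

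Let $H$ be the hull of $V_0\cap j^{-1}(\theta'(W\cup T))$. It lies in $V_0$, and by semicontinuity it lies in $N$. The maximum principle for $u$ shows that $H\subset N_0$, provided the perturbations were small. The maximum principle for the function $v$ belonging to $M''$ then gives
$$H\subset U\cup M'' .$$

The set $Z=K_2\cap f^{-1}(H)$ is $\mathcal O(X)$-convex. By (6.1) it contains $F_1^{-1}(\theta'(W\cup T))$, and $F_1(Z)\subset\theta'(W_*\cup T)$. Hence $\theta'^{-1}\circ F_1$ is holomorphic near $Z$. Multiplying the two formal homotopies, we see that it is formally holomorphic relative to an $\mathcal O(X)$-convex neighborhood of $Z$, with the same formal normal bundle. So it is holomorphic over $W\cup T$. Finally, $\theta'^{-1}\circ\Theta_1$ is close to the identity on $W$. ♠

*Proof of theorem 1.3.* Let $X_1\subset X_2\subset\cdots$ exhaust $X$. We construct maps $F_j$, increasing closed balls $L_j$ centered at $0$ of radius at least $j$, and increasing $\mathcal O(X)$-convex sets $K_j$. The map $F_j$ is holomorphic over $L_j$, with $K_j$ as in definition 6.1, and

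(i) $K_{j+1}\supset K_j\cup X_j$;

(ii) $F_{j+1}$ is as close to $F_j$ on $K_j$ as we wish;

(iii) $F_{j+1}(X\setminus\operatorname{int}K_j)\cap L_j=\emptyset$.

Proposition 6.2, applied to $F_0$ and the empty set, starts the induction.

Given $F_j$, choose $\mathcal O(X)$-convex sets with $K_j\cup X_j\Subset K'\Subset K''$. Proposition 4.3 gives a map $F'$ which is formally holomorphic relative to $K''$, is close to $F_j$ on $K_j$, and takes $X\setminus\operatorname{int}K_j$ outside $L_j$. By lemma 2.4 we may assume that $L_j\cup F'(K')$ is polynomially convex; the small perturbation needed for this extends to a small diffeotopy of $\mathbf C^q$.

Let $W$ be a polynomially convex neighborhood of $L_j\cup F'(K')$ which misses $F'(X\setminus\operatorname{int}K'')$. Then $F'$ is holomorphic over $W$. Choose a ball $L_{j+1}\Supset W$, and let $F_{j+1}=\Theta\circ F'$ be given by proposition 6.2.

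Since $\Theta$ is close to the identity on $W$, we have (ii) and (iii). We also have $F_{j+1}(K')\subset L_{j+1}$. Hence $K'\subset K_{j+1}$, which is (i).

If the approximations are close enough, the $F_j$ converge to an injective holomorphic immersion $F:X\to\mathbf C^q$ with $|F-F_j|<1$ on $K_j$. By (iii), $|F|\ge j-1$ on $K_{j+1}\setminus K_j$. Therefore $F$ is proper. ♠
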